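# On a numerical criterion for the cone conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a klt Calabi–Yau pair satisfies the pseudoeffective cone conjecture if and only if every big class of large volume dominates a nonzero integral pseudoeffective class. We verify this condition, in every dimension, whenever the Beauville–Bogomolov decomposition has no strict Calabi–Yau factor. For strict Calabi–Yau varieties, we reduce it to classes whose Seshadri constant is comparable to the $n$-th root of their volume.

## 1. Introduction

The case of Campana–Peternell's conjecture left open in [Liu21] concerns a strictly nef divisor on a Calabi–Yau threefold. Behind it lies the problem of describing the cones of divisors on Calabi–Yau varieties. The expected answer is due to Morrison, Kawamata and Totaro. By a *Calabi–Yau pair* we mean a projective klt pair $(X,\Delta)$ with $\Delta$ an effective $\mathbb Q$-divisor and $K_X+\Delta\sim_{\mathbb Q}0$.

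**Conjecture 1.1** (see [Tot10]). *Let $(X,\Delta)$ be a $\mathbb Q$-factorial Calabi–Yau pair. Then $\operatorname{Aut}(X,\Delta)$ has a rational polyhedral fundamental domain on the effective nef cone, and the group $\operatorname{PsAut}(X,\Delta)$ of pseudo-automorphisms has one on the effective movable cone.*

Let $\Gamma$ be the image of $\operatorname{PsAut}(X,\Delta)$ in $\operatorname{GL}(N^1(X))$. The conjecture has a pseudoeffective and an effective form.

**Conjecture 1.2.** *There is a rational polyhedral cone $\Pi$ with $\Gamma\cdot\Pi\supset\operatorname{Big}(X)$ which consists of*

- **(P)** *pseudoeffective classes, respectively*
- **(E)** *effective classes.*

We write **(GMM)** for the existence of good minimal models of projective klt pairs with pseudoeffective log canonical divisor. Proofs have appeared in recent preprints ([OAI26], see also [HJL26]), and we indicate every use of it. Under (GMM), statement (E) implies Conjecture 1.1 and the finiteness of small $\mathbb Q$-factorial modifications up to isomorphism [GLSW24].

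Conjecture 1.1 is known for surfaces [Tot10] and abelian varieties [PS12]. Its version for rational hulls is known for $\mathbb Q$-factorial terminal symplectic varieties with $b_2\ge5$ [LMP24]. Descent to finite quotients is proved for well-clipped cones in [Gac25]. Rationally connected pairs are treated in [RC26] under Assumption 1.1 of that paper.

Our first result removes the group from the problem. Let $\Lambda\subset N^1(X)$ be the lattice of classes of Weil divisors, and write $L\ge D$ if $L-D$ is pseudoeffective.

**Theorem 1.3** (= Theorems 3.2 and 3.4). *For a $\mathbb Q$-factorial Calabi–Yau pair, the following are equivalent.*

1. *Statement* (P) *holds.*
2. *Every big class $L$ of sufficiently large volume satisfies $L\ge D$ for some nonzero pseudoeffective $D\in\Lambda$.*
3. *Every big $L\in\Lambda$ of sufficiently large volume is the midpoint of two distinct big classes in $\Lambda$.*

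*Under* (GMM)*, statement* (E) *is equivalent to* (2) *with $D$ an effective class.*

Condition (2) passes easily to products and finite quotients. We can therefore check it on the factors of the decomposition recalled in Subsection 2.3. Statements about a factor refer to a small $\mathbb Q$-factorialization of it.

**Theorem 1.4.** *Let $(X,\Delta)$ be a $\mathbb Q$-factorial Calabi–Yau pair of any dimension.*

1. *If* (P) *holds for its strict Calabi–Yau factors, then* (P) *holds for $(X,\Delta)$. In particular,* (P) *holds if there is no such factor.*
2. *Assume* (GMM)*. If* (E) *holds for the strict Calabi–Yau factors, and rational pseudoeffective classes on the symplectic factors are effective, then Conjecture 1.1 holds for $(X,\Delta)$.*

Part (1) uses neither abundance nor a global Torelli theorem for symplectic varieties, and it has no hypothesis on $b_2$. We claim no priority over [RC26] for rationally connected pairs.

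We do not prove the conjecture for strict Calabi–Yau varieties. Corollary 4.4 isolates the classes that remain to be treated. Section 3 proves the criterion. Section 4 verifies it, using the generic nefness theorem of Ou that also underlies the non-vanishing result of [Liu21].

We work over $\mathbb C$. Classes are real numerical classes, and a class is *effective* if it contains an effective $\mathbb R$-divisor. We use the decomposition $L=P_\sigma(L)+N_\sigma(L)$ of [Nak04].

## 2. Preliminaries

### 2.1. Cones of polyhedral type

Let $C\subset\Lambda_{\mathbb R}$ be an open convex cone whose closure contains no line. Let $C_+$ be the convex hull of the rational points of $\overline C$, and let $\Gamma\subset\operatorname{GL}(\Lambda)$ preserve $C$.

**Theorem 2.1** ([Loo14, Propositions 4.1 and 4.6, and §5]). *The following are equivalent.*

- *There is a rational polyhedral cone $\Pi\subset C_+$ with $\Gamma\cdot\Pi\supset C$.*
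- *The extreme points of $\operatorname{conv}(C\cap\Lambda)$ form finitely many $\Gamma$-orbits.*

*If they hold and $F$ is a face of $C_+$, then they also hold for the relative interior $F^\circ$ and the stabilizer $\Gamma_F$. Moreover, $F=C_+\cap\xi^\perp$ for an integral linear form $\xi$ that is nonnegative on $C$.*

### 2.2. Polarized Calabi–Yau pairs

**Theorem 2.2** ([Bir23, Corollaries 1.4 and 1.6]). *Consider Calabi–Yau pairs $(Y,\Delta_Y)$ of fixed dimension, with coefficients in a fixed finite set, together with ample Weil divisors $L_Y$. There is a uniform $m>0$ with $|mL_Y|\neq\emptyset$. If $\operatorname{vol}(L_Y)$ is bounded and $N_Y\in|mL_Y|$, then the couples $(Y,\operatorname{Supp}(\Delta_Y+N_Y))$ are bounded.*

**Theorem 2.3** ([Ser26], Theorems A and B in their versions for klt pairs). *Consider Calabi–Yau pairs $(Y,\Delta_Y)$ in one crepant birational class, with very ample divisors $A$ such that $A^{\dim Y}$ and $A^{\dim Y-1}\cdot\operatorname{Supp}\Delta_Y$ are bounded. Then the triples $(Y,\Delta_Y,[A])$, where $[A]$ is the numerical class, form finitely many isomorphism classes.*

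### 2.3. The decomposition theorem

By [MW21] and [HP19], a Calabi–Yau pair has a finite quasi-étale cover
$$(R,\Delta_R)\times A\times\prod_i Y_i\times\prod_j Z_j. \tag{2.1}$$
Here $R$ is rationally connected, $A$ is abelian and the $Z_j$ are irreducible symplectic. The $Y_i$ are *strict Calabi–Yau*: they are canonical of dimension at least $3$, they have $K_{Y_i}\sim0$, and no quasi-étale cover carries a nonzero reflexive $q$-form with $0<q<\dim Y_i$.

If some quasi-étale cover of $R$ is not rationally connected, we decompose it again, which lowers $\dim R$. So we may and do require that *all quasi-étale covers of $R$ are rationally connected*. These covers carry no nonzero reflexive forms of positive degree [GKKP11, Theorem 5.1]. Theorem 1.4 refers to any decomposition of this kind.

### 2.4. Slopes

On a $\mathbb Q$-factorial projective variety, a class is pseudoeffective if and only if it is nonnegative on every movable curve class $\xi$ [BDPP13]. Harder–Narasimhan filtrations exist with respect to $\xi$, and the maximal slope $\mu_{\max}$ is additive under reflexive tensor products [GKP16].

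**Theorem 2.4** ([Ou23, Theorem 1.4]). *Let $(X,\Delta)$ be a $\mathbb Q$-factorial projective lc pair with $-(K_X+\Delta)$ nef. Then $-c_1(\mathcal G)$ is pseudoeffective for every subsheaf $\mathcal G\subset\Omega_X^{[1]}$.*

## 3. The numerical criterion

In this section, $(X,\Delta)$ is a $\mathbb Q$-factorial Calabi–Yau pair of dimension $n$. We call condition (2) of Theorem 1.3 **(S)**, and its version with $D$ effective **(S$^e$)**.

It suffices to check these conditions for rational $L$, since a big class dominates rational classes of almost the same volume. By homogeneity, for any fixed $k$ they give $L\ge kD$ once $\operatorname{vol}(L)$ is large enough.

**Lemma 3.1.** *Fix $v>0$. Let $\mathcal V_v$ be the set of big $L\in\Lambda$ such that $\operatorname{vol}(L)\le v$ and $L-E$ is not big for any prime divisor $E$. Then $\mathcal V_v/\Gamma$ is finite.*

*Proof.* Represent $L\in\mathcal V_v$ by a Weil divisor. By [BCHM10], it has an ample model $\phi\colon X\dashrightarrow Y$, which is a birational contraction. The pair $(Y,\Delta_Y=\phi_*\Delta)$ is crepant birational to $(X,\Delta)$, and $\phi_*L$ is ample with the same section ring as $L$. So Theorem 2.2 gives $N\in|mL|$ with $m$ independent of $L$.

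All coefficients of $N$ are at most $m$. Indeed, if a prime divisor $E$ had coefficient $a>m$, then
$$L-E=\Big(1-\frac ma\Big)L+\frac ma\Big(L-\frac amE\Big)$$
would be big.

By Theorem 2.2, there is thus a very ample $A$ on $Y$ for which $Y$, $\operatorname{Supp}\Delta_Y$ and $N_Y=\phi_*N$ have bounded degrees. By Theorem 2.3, we may fix $(Y,\Delta_Y,[A])$.

The divisors contracted by $\phi$ have log discrepancy at most $1$ for $(Y,\Delta_Y)$. A klt pair has only finitely many such exceptional divisors, so we may also fix the set of contracted divisors. Choose a $\mathbb Q$-factorial model $\mu\colon Y'\to Y$ extracting exactly this set [BCHM10]. Then $\psi=\mu^{-1}\phi$ is an isomorphism in codimension one.

Since $N_Y$ has bounded degree, it is contained in a member of $|kA|$ for a bounded $k$. Hence
$$0\le\psi_*N\le k\mu^*A+m\sum_{E\ \mu\text{-exceptional}}E .$$
Only finitely many integral classes satisfy these inequalities. Finally, any two such maps $\psi$ differ by an element of $\operatorname{PsAut}(X,\Delta)$. ∎

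**Theorem 3.2.** *Conditions* (1)*,* (2) *and* (3) *of Theorem 1.3 are equivalent. Moreover,* (E) *implies* (S$^e$)*.*

*Proof.* Assume (1), and let $D_1,\dots,D_r\in\Lambda\setminus\{0\}$ generate $\Pi$. Write a big class as $L=\gamma(\sum a_jD_j)$ with $\gamma\in\Gamma$ and $a_j\ge0$. If $\operatorname{vol}(L)>\operatorname{vol}(\sum D_j)$, then some $a_j\ge1$, so $L\ge\gamma D_j$. This proves (2), and also the last assertion.

Assume (2). If $\operatorname{vol}(L)$ is large, then $L\ge2D$ for a nonzero pseudoeffective $D\in\Lambda$. Both $L\pm D$ are then big, which gives (3).

Assume (3). The extreme points of $\operatorname{conv}(\operatorname{Big}(X)\cap\Lambda)$ then have volume at most some $v$. They lie in $\mathcal V_v$, since $L$ is the midpoint of $L\pm E$. Lemma 3.1 and Theorem 2.1 give (1). ∎

The same lemma shows, for every Calabi–Yau pair, that the volume function and the lattice determine $\Gamma$ up to finite index.

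**Corollary 3.3.** *The group $\Gamma$ has finite index in the group $G$ of automorphisms of $\Lambda$ that preserve the volume function.*

*Proof.* The group $G$ preserves $\operatorname{Big}(X)$. If $L$ is an extreme point as above, then $G\cdot L\subset\mathcal V_{\operatorname{vol}(L)}$. So $G\cdot L$ is a finite union of $\Gamma$-orbits. The stabilizer of $L$ is finite, because it preserves the bounded neighbourhood $\{x: -L\le x\le L\}$ of $0$. ∎

**Theorem 3.4.** *Under* (GMM)*, condition* (S$^e$) *implies* (E)*.*

*Proof.* Put $C=\operatorname{Big}(X)$. By Theorem 3.2, it suffices to show that every class in $C_+$ is effective. Otherwise, let $F$ be a face of minimal dimension containing a class that is not effective.

**Step 1.** *The face $F$ contains a nonzero effective class.*

Take $M\in F^\circ\cap\Lambda$ and an ample class $A$. If $P=P_\sigma(M)\equiv0$, then $M$ is effective. Otherwise,
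$$\operatorname{vol}(A+kM)\ge\operatorname{vol}(A+kP)\ge nk\,A^{n-1}\cdot P\longrightarrow\infty .$$
The second inequality is clear when $P$ is the pushforward of a nef class from a birational model. It holds on the closed movable cone by continuity.

Write $F=C_+\cap\xi^\perp$ as in Theorem 2.1. For large $k$, we have $A+kM\ge(\xi(A)+1)D$ for a nonzero effective $D\in\Lambda$. Thus $0\le\xi(D)<1$, and $D\in F$.

**Step 2.** *The interior $F^\circ$ contains an effective class.*

Suppose not. Then the convex cone of effective classes in $F$ lies in a proper face $F'$. By minimality, $F'$ contains every proper face of $F$, so it is $\Gamma_F$-invariant. By Step 1, it is nonzero. Let $\xi'$ be an integral form cutting out $F'$ as in Theorem 2.1.

On $F^\circ$, consider
$$\varphi(x)=\int_{F^\vee}e^{-\eta(x)}\,d\eta ,$$
where the dual cone is taken with respect to the span of $F$. This function is $\Gamma_F$-invariant and homogeneous of negative degree. It decreases when an element of $F$ is added, and it tends to infinity at the boundary.

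Choose $x\in F^\circ\cap\Lambda$ and $0\neq y\in F'$. The path $x_t=x-ty$ reaches the boundary at some $t_0>0$. By Theorem 2.1, for $t<t_0$ there is $\gamma_t\in\Gamma_F$ with $\gamma_tx_t=u_t+w_t$. Here $w_t\in F'$, and $u_t$ lies in the cone generated by a fixed finite subset of $F^\circ$. We have
$$\xi'(u_t)=\xi'(\gamma_tx)\ge1 .$$
Hence $\varphi(x_t)\le\varphi(u_t)$ stays bounded as $t\to t_0$, a contradiction.

**Step 3.** *Every $M\in F^\circ$ is effective.*

By Step 2, there is an effective divisor $E$ in $F^\circ$. Its components lie in $F$, so we may take it rational. Choose $a,b>0$ with $0\le N:=M-aE\le bE$.

Let $g\colon W\to Z$ be the Iitaka fibration of $E$ on smooth models, and pull all classes back to $W$. By (GMM), $E$ has numerical dimension zero on a very general fibre. So does $N$. By [Leh14, Theorem 1.3], after a birational modification of $g$ we have
$$P_\sigma(N)\equiv P_\sigma(g^*B)$$
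for a pseudoeffective class $B$ on $Z$. If $Z$ is a point, we are done. Otherwise $E-g^*H$ is effective for some big class $H$. It remains to show that $P_\sigma(g^*B)+ag^*H$ is effective.

Let $S$ be the reduced support of $N_\sigma(g^*B)$, and choose effective divisors $B_\delta\equiv B+\delta H$. By lower semicontinuity of asymptotic multiplicities [Nak04, III.1.7], for each $\varepsilon>0$ and all small $\delta>0$ the divisor
$$g^*B_\delta-N_\sigma(g^*B)+\varepsilon S$$
is effective. In particular $S$ is vertical, so $(a-\delta)g^*H-\varepsilon S$ is an effective class for small $\varepsilon$ and $\delta$. Adding the two classes proves Step 3.

Proper faces of $F$ are effective by minimality, so Step 3 contradicts the choice of $F$. ∎

**Lemma 3.5.** *Each of* (S) *and* (S$^e$) *has the following properties, for $\mathbb Q$-factorial projective klt varieties.*

1. *It is invariant under isomorphisms in codimension one.*
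2. *It passes from $X'$ to $X$ if $\pi\colon X'\to X$ is a generically finite surjective morphism that contracts no divisor.*
3. *It passes from $X_1$ and $X_2$ to $X_1\times X_2$ if $H^1(X_1,\mathcal O_{X_1})=0$.*

*Proof.* The first assertion is clear.

For (2), if $\operatorname{vol}(L)$ is large, then $\pi^*L\ge(\deg\pi)D'$ for a suitable $D'\neq0$. Hence $L\ge\pi_*D'$. To see that $\pi_*D'\neq0$, let $B$ be the pullback of an ample class. Then $B^{n-1}$ is positive on every prime divisor. Write $B\equiv H+E$ with $H$ ample and $E$ effective. For any class $P$ in the closed movable cone, $B^{n-1}\cdot P\ge H^{n-1}\cdot P$. Applying these facts to $N_\sigma(D')$ and $P_\sigma(D')$ gives $B^{n-1}\cdot D'>0$.

For (3), passing to resolutions shows that $\operatorname{Cl}(X_1\times X_2)=\operatorname{Cl}(X_1)\oplus\operatorname{Cl}(X_2)$. A big class is therefore a sum $L_1+L_2$ of big classes from the factors. Its volume is a fixed multiple of $\operatorname{vol}(L_1)\operatorname{vol}(L_2)$. If this is large, so is one of the two volumes. ∎

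## 4. Small divisors on Calabi–Yau pairs

### 4.1. A Wronskian inequality

The required integral classes come from subsheaves of the cotangent sheaf. The proof below draws on three earlier ideas: differentiating sections in families [EKL95], obtaining fibrations from gaps between successive minima (Nakamaye, [HK03], [AI20]), and estimating slopes of jet sheaves (Ran–Clemens).

**Theorem 4.1.** *There is $c=c(n)>0$ with the following property. Let $(X,\Delta)$ be a $\mathbb Q$-factorial projective lc pair of dimension $n$ with $-(K_X+\Delta)$ nef, and let $L$ be a big $\mathbb Q$-divisor. Then there is a nonzero saturated subsheaf $\mathcal G\subset\Omega^{[1]}_X$ such that*
$$L\ge c\operatorname{vol}(L)^{1/n}\,\big(-c_1(\mathcal G)\big).$$
*Moreover, one of the following holds.*

1. *The rank of $\mathcal G$ is less than $n$, and $\mathcal G$ is the conormal sheaf of an algebraically integrable foliation.*
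2. *We have $\mathcal G=\Omega_X^{[1]}$, and for sufficiently divisible $m$ the system $|mL|$ separates jets of order $\lfloor c\operatorname{vol}(L)^{1/n}m\rfloor$ at a general point.*

*Proof.* Throughout, $m$ is sufficiently divisible.

**Step 1.** *Leading forms.*

Let $K=\mathbb C(X)$. Filter $H^0(X,mL)\otimes K$ by the order of vanishing at the tautological $K$-point. After trivializing $L$ there, the leading forms make up a graded subspace $W_m\subset\operatorname{Sym}\Omega_K$ with
$$\dim W_m=h^0(mL),\qquad W_mW_{m'}\subset W_{m+m'}.$$
The space $W_m$ is closed under partial derivatives. Indeed, view an element of $H^0(X,mL)\otimes K$ as a family $s(x,y)$ of sections in $y$, and differentiate in $x$. Up to sign, this differentiates the leading form along the diagonal.

Extend scalars to $\overline K$. For a nonzero linear form $\lambda$, put
$$\ell(\lambda)=\sup\{j/m:\lambda^j\in W_m\}.$$
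The span $G^t$ of the forms with $\ell(\lambda)>t$ is Galois invariant, hence defined over $K$. Set
$$d_i=\sup\{t:\dim G^t\ge i\}\quad(1\le i\le n),\qquad d_{n+1}=0 .$$
Since $L$ is big, $\infty>d_1\ge\dots\ge d_n>0$. We claim that
$$\operatorname{vol}(L)\le n!\,d_1\cdots d_n. \tag{4.1}$$

The annihilator $I$ of $W_m$ under the apolarity pairing is a homogeneous ideal of colength $\dim W_m$. Its degree $j$ part vanishes at $\lambda$ exactly when $\lambda^j\in W_m$. So for $j>d_im$, the zero set of $I_j$ has dimension at most $i-1$. Choosing elements successively for $i=n,\dots,1$, we find a regular sequence in $I$ with degrees $\lfloor d_im\rfloor+1$. Thus $h^0(mL)\le\prod(d_im+1)$, which proves (4.1).

**Step 2.** *The choice of $\mathcal G$.*

Put
$$C=2^{n-1}n\cdot n!,\qquad \delta=\frac1{4n^2(n+1)C}.$$
Let $q$ be the first index with $d_{q+1}\le\delta d_q$. By (4.1),
$$d_q\ge\delta^{n}\big(\operatorname{vol}(L)/n!\big)^{1/n}. \tag{4.2}$$
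The space $G=G^{d_q/2}$ has dimension $q$. Let $\mathcal G$ be the corresponding saturated subsheaf.

Choose a basis $\lambda_1,\dots,\lambda_n$ with $\ell(\lambda_i)>d_i/2$. Its first $q$ members span $G$. Taking products and derivatives gives
$$\operatorname{Sym}^jG\subset W_m\qquad\text{for } j\le d_qm/(2n). \tag{4.3}$$
If $q=n$, this gives the assertion on jets.

Next, take a monomial order that first compares the degree in $\lambda_{q+1},\dots,\lambda_n$. The leading exponents of the $W_m$, divided by $m$, define an Okounkov body $B$. Its volume is $\operatorname{vol}(L)/n!\le\prod d_i$ by [LM09] and (4.1). It contains $0$ and the points $(d_i/2)e_i$.

For $u\in B$, consider the simplex with vertices $0$, $u$ and $(d_k/2)e_k$ for $k\neq i$. Comparing its volume with that of $B$ gives $u_i\le2^{n-1}n!\,d_i$. Consequently,
$$\text{every element of } W_m \text{ has degree at most } Cd_{q+1}m \text{ in the variables complementary to } G. \tag{4.4}$$
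This degree does not depend on the choice of complement.

**Step 3.** *The slope estimate.*

Fix a movable curve class $\xi$, and put $\mu=-c_1(\mathcal G)\cdot\xi\ge0$. Let $\mathcal Q=\Omega_X^{[1]}/\mathcal G$, and let $\mathcal G/\mathcal G'$ be the last Harder–Narasimhan quotient of $\mathcal G$. Using Theorem 2.4, we obtain
$$\mu_{\max}(\mathcal G')\le0,\qquad \mu_{\max}(\mathcal G/\mathcal G')\le-\mu/n,\qquad \mu_{\max}(\mathcal Q)\le\mu .$$
For the last inequality, apply that theorem to the preimage of a subsheaf of $\mathcal Q$.

Choose a basis of $\Omega_K$ adapted to $\mathcal G'\subset\mathcal G$. A monomial then has a type $(\alpha,\beta,\gamma)$, given by its degrees in the three groups of variables. Take a monomial order that compares first $\gamma$ and then $\beta$.

Outside a set of codimension two, filter the trivial bundle $H^0(X,mL)\otimes\mathcal O_X$ by order of vanishing, and refine the filtration by $(\gamma,\beta)$. The graded piece of type $(\alpha,\beta,\gamma)$ embeds in
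$$\operatorname{Sym}^\alpha\mathcal G'\otimes\operatorname{Sym}^\beta(\mathcal G/\mathcal G')\otimes\operatorname{Sym}^\gamma\mathcal Q\otimes\mathcal O_X(mL).$$
Its rank is the number of leading monomials of $W_m$ of that type. The trivial bundle has degree zero, so
$$0\le\sum\big(mL\cdot\xi-\beta\mu/n+\gamma\mu\big),$$
where the sum runs over all leading monomials.

By (4.4), we have $\gamma/m\le Cd_{q+1}$. The average of $\beta/m$ tends to the mean of the corresponding linear function on the Okounkov body for this order. That function is nonnegative, and its maximum is at least $d_q/(2n)$ by (4.3). Its mean is therefore at least $d_q/(2n(n+1))$. Hence
$$L\cdot\xi\ge\Big(\frac{d_q}{2n^2(n+1)}-Cd_{q+1}\Big)\mu\ge\frac{d_q}{4n^2(n+1)}\,\mu .$$
The sheaf $\mathcal G$ does not depend on $\xi$, so (4.2) gives the required inequality.

**Step 4.** *Algebraic integrability when $q<n$.*

For very general $x$, let $B_x(t)$ be the common zero set of all sections of all $mL$ with order greater than $tm$ at $x$. The successive minima
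$$\varepsilon_i=\inf\{t:\operatorname{codim}_xB_x(t)<i\}$$
satisfy $\prod\varepsilon_i\le\operatorname{vol}(L)$ by [AI20]. The tangent cone of $B_x(t)$ at $x$ is annihilated by $G^t$, so $\varepsilon_i\ge d_i$. Together with (4.1), this gives $\varepsilon_i\le n!\,d_i$.

Set $t=2\cdot n!\,d_{q+1}$. Then $\varepsilon_{q+1}<t$ and $2t<d_q/2$. So both $B_x(t)$ and $B_x(2t)$ have codimension $q$ at $x$, with tangent cones in $\mathcal G_x^\perp$. Let $V\ni x$ be a component of $B_x(t)$ of codimension $q$. It is also a component of $B_x(2t)$.

A section of order greater than $2tm$ at $x$ extends to a family of such sections as $x$ varies. Its parameter derivatives of order at most $tm$ vanish on the family of the $V$, and this family dominates $X$. By the differentiation argument of [EKL95, §2], the section has order greater than $tm$ along $V$. Therefore $B_y(t)\subset B_x(2t)$ for $y\in V$.

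A very general point $y$ of $V$ is very general in $X$, and $B_x(2t)$ coincides with $V$ near $y$. By dimension, so does $B_y(t)$. Hence $T_yV=\mathcal G_y^\perp$. Thus $\mathcal G^\perp$ has an algebraic integral variety through a very general point, and it is an algebraically integrable foliation. ∎

**Lemma 4.2.** *Assume* (GMM)*. If $(X,\Delta)$ in Theorem 4.1 is a Calabi–Yau pair, then $-c_1(\mathcal G)$ is effective.*

*Proof.* In case (2), the class is $[\Delta]$. In case (1), it is $K_{\mathcal F}+\Delta$, where $\mathcal F=\mathcal G^\perp$.

Apply weak semistable reduction [AK00] to a fibration defining $\mathcal F$ on a resolution of $X$, and then take a log resolution. We obtain a fibration $W\to Y$ of smooth projective varieties and a generically finite morphism $h\colon W\to X$. At the generic point of any divisor not contracted by $h$, the map $W\to Y$ is smooth and $T_{W/Y}\to h^*\mathcal F$ is an isomorphism. So
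$$h_*K_{W/Y}\equiv(\deg h)K_{\mathcal F}.$$

Write $K_W+B_0=h^*(K_X+\Delta)$, and let $B$ be the horizontal positive part of $B_0$. Then $(W,B)$ is klt, and $(\deg h)\Delta-h_*B$ is effective. On a general fibre, $K_W+B$ is $\mathbb Q$-linearly equivalent to an effective divisor, hence abundant by (GMM).

For fibrations with this property, the log Iitaka inequality of [Has20], in its form for $K_{W/Y}$, gives $\kappa(W,K_{W/Y}+B)\ge0$. Pushing forward by $h$ proves the lemma. ∎

### 4.2. The factors of the decomposition

**Proposition 4.3.** *Small $\mathbb Q$-factorializations of the factors $R$, $A$ and $Z_j$ in* (2.1) *satisfy* (S)*. The factor $A$ satisfies* (S$^e$)*, and so does $R$ under* (GMM)*.*

*Proof.* For $A$, apply [PS12] and Theorem 3.2.

For $R$, apply Theorem 4.1. The class $D=-c_1(\mathcal G)$ is integral, and it is pseudoeffective by Theorem 2.4. Suppose that $D\equiv0$. Since $H^1(R,\mathcal O_R)=0$, the sheaf $\det\mathcal G$ is then torsion. It becomes trivial on a cyclic quasi-étale cover, which therefore carries a nonzero reflexive form of positive degree. This contradicts the choice of $R$. So $D\neq0$ and (S) holds. Lemma 4.2 gives (S$^e$).

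Finally, let $Z$ be a $\mathbb Q$-factorial symplectic factor of dimension $2r$ and Picard number $\rho$. We use the standard properties of its Beauville–Bogomolov form $q$ (see [BL22], [LMP24]):

- the form $q$ has signature $(1,\rho-1)$ on $N^1(Z)$;
- its positive cone $\mathcal C$ consists of big classes;
- for big $L$, the class $P=P_\sigma(L)$ lies in $\mathcal C$, and $\operatorname{vol}(L)=c_Z\,q(P)^r$ for a constant $c_Z>0$.

The set $\{x:P\pm x\in\mathcal C\}$ is convex and symmetric. The real orthogonal group is transitive on the rays of $\mathcal C$, so the measure of this set is a fixed multiple of $q(P)^{\rho/2}$. If $\operatorname{vol}(L)$ is large, Minkowski's theorem gives a nonzero $D\in\Lambda$ in it. Then $L\pm D$ are big. This is condition (3) of Theorem 1.3, which is equivalent to (S). ∎

*Proof of Theorem 1.4.* In (1), every factor of (2.1) satisfies (S), by Proposition 4.3 and Theorem 3.2. In (2), every factor satisfies (S$^e$). All factors other than $A$ have $H^1(\mathcal O)=0$. By Lemma 3.5, the respective condition passes to a small $\mathbb Q$-factorialization of the product, and then to $X$. Theorem 3.2 gives (1). Theorem 3.4 and [GLSW24] give (2). ∎

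For the remaining factors, Theorem 4.1 disposes of all classes with small Seshadri constant.

**Corollary 4.4.** *Let $Y$ be a $\mathbb Q$-factorial strict Calabi–Yau variety of dimension $n$. Then* (P) *holds if and only if* (S) *holds for those big $\mathbb Q$-divisors $L$ whose moving Seshadri constant at a very general point is at least $c(n)\operatorname{vol}(L)^{1/n}$.*

*Proof.* For any other $L$, case (1) of Theorem 4.1 occurs. Then $c_1(\mathcal G)\neq0$, by the covering argument in Proposition 4.3. So $L\ge-c_1(\mathcal G)$ provides the required class once $\operatorname{vol}(L)\ge c^{-n}$. Now apply Theorem 3.2. ∎

**Remark 4.5.** By Theorem 1.4 and Corollary 4.4, the pseudoeffective cone conjecture for all Calabi–Yau pairs is equivalent to a positive answer to the following question, which we leave open.

**Question 4.6.** Let $Y$ be a fixed $\mathbb Q$-factorial strict Calabi–Yau variety. Does every big class with sufficiently large moving Seshadri constant at a very general point dominate a nonzero integral pseudoeffective class?
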